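\documentclass[twoside,centertags]{amsart}
\usepackage[cmtip,all]{xy}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\hofib}{hofib}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\Wh}{\mathbf{Wh}}
\newcommand{\BCobSp}{\mathbf{BCob}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\STop}{\mathrm{STop}}
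\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\hAut}{\mathrm{hAut}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title[The connectivity of the excisive $A$-theory characteristic]
{Topological cobordism categories and the connectivity of the excisive $A$-theory characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Raptis and Steimle lifted the $A$-theory characteristic on the cobordism category of topological $d$-manifolds with boundary along the assembly map, and conjectured that the connectivity of the lift tends to infinity with $d$. We prove this conjecture. For odd $d\geq 9$ the lift is $(d-4)$-connected, which is optimal up to an additive constant. For even $d\geq 10$ it is $\lfloor (d+1)/3\rfloor$-connected, and it is rationally $(d-4)$-connected when $d$ is large. The proof identifies the homotopy groups of the smooth concordance space of $D^{2n}$ in terms of $A$-theory, at all primes, in degrees up to $2n-6$. This is about three times the range given by Igusa's stability theorem.
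\end{abstract}

\maketitle

\section{Introduction}

Dwyer, Weiss, and Williams \cite{DWW} showed that the $A$-theory Euler characteristic of a bundle of compact topological manifolds lifts along the assembly map. In \cite[Theorem 3.6]{RS}, Raptis and Steimle obtained such a lift for the whole cobordism category of topological $d$-manifolds with boundary, in the form of a bivariant transformation $\tau^\%$. For an $\RR^d$-bundle $\xi$ over a space $X$, its covariant part is a map of spectra
\[
\overline\tau^\%(\xi)\colon \Omega\BCobSp(\xi)\longrightarrow \bA^\%(X)\simeq \bA(*)\wedge X_+ .
\]
They conjectured that the connectivity of this map tends to infinity with $d$ \cite[Conjecture 3.8]{RS}.

In this paper we prove the conjecture with an explicit range. Theorem \ref{main} states that $\overline\tau^\%$ is \emph{$(d-4)$-connected for odd $d\geq 9$}, and $\lfloor (d+1)/3\rfloor$-connected for even $d\geq 10$. Thus the stabilized cobordism category is a model for the assembly map (Corollary \ref{assembly}). For $d\geq 25$ of either parity, the map is rationally $(d-4)$-connected and in general not $(d+5)$-connected (Proposition \ref{sharp}). Our range is therefore optimal up to an additive constant for odd $d$, and rationally for all $d$. We do not determine the optimal integral range for even $d$.

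By the work of Gomez-Lopez and Kupers \cite{GLK} and smoothing theory, the source of $\overline\tau^\%$ over a point is governed by the smooth concordance space $\cC(D^{d-1})$. Our main step is Theorem \ref{disc}, which provides a $(2n-4)$-connected map from $B\cC(D^{2n})$ to the homotopy fiber of the unit $QS^0\to A(*)$, in a form that can be compared with $\tau^\%$. The homotopy groups of these two spaces were known to agree up to degree about $2n/3$, by Igusa's theorem \cite{Ig} and the stable parametrized $h$-cobordism theorem \cite{Wa1, WJR}. Our argument for odd $d$ uses neither of these theorems.

The closest earlier result is due to Krannich \cite{Kr}. He connected $B\cC(D^{2n})$ with the looped $K$-theory space of $\ZZ$ by maps which are $p$-locally $\min(2n-4,2p-4-n)$-connected. He also announced a sequel without restrictions on torsion, which to our knowledge has not appeared. We follow his strategy of combining Morlet's disjunction lemma with the theorem of Botvinnik and Perlmutter on handlebodies \cite{BP}. The use of self-embeddings goes back to Weiss \cite{We2}, and framed self-embeddings of handlebodies are central to the rational calculations of Krannich and Randal-Williams \cite{KRW}.

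The new ingredient is an argument which works at all primes. We connect the framed self-embeddings of a handlebody with $\GL_g(\Sph)$ through a sequence of fibrations, and study the \emph{chain complexes} of the fibers instead of their homotopy or homology groups. In a range, these complexes are built by homotopy colimits and extensions from representations $H^{\otimes a}\otimes (H^\vee)^{\otimes b}$ with $a\neq b$, where $H=\ZZ^g$. The stable homology of $\GL_g(\ZZ)$ with such coefficients vanishes integrally. Symmetric groups enter only through homotopy orbits, so no primes need to be inverted. Theorem \ref{formal} is the formal version of this argument, and Section 3 applies it to handlebodies.

\section{Negligible Coefficient Systems}

\subsection{Preliminaries}
A map is \emph{$k$-connected} if it is bijective on $\pi_j$ for $j<k$ and surjective on $\pi_k$. It is \emph{homologically $k$-connected} if the same holds for integral homology. A spectrum or chain complex is \emph{$k$-connective} if its homotopy, respectively homology, vanishes below degree $k$. Fibers are homotopy fibers, tensor products are derived, and equivariant maps are understood in the homotopy (Borel) sense. For a spectrum $E$ we write $C_*(E)=H\ZZ\wedge E$.

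We fix $n\geq 4$ and put
\[r=2n-2.\]
Let $H=\ZZ^g$ and $H^{a,b}=H^{\otimes a}\otimes (H^\vee)^{\otimes b}$. In this section, $Z$ and $Z'$ are connected spaces over $B\GL_g(\ZZ)$. A \emph{system} on $Z$ is a functor from the $\infty$-groupoid $Z$ to chain complexes, or to spaces or spectra if so specified. A \emph{natural} map is a map of systems. The homotopy colimit of a system $N$ is written $C_*(Z;N)$. We call the system $H^{a,b}[c]$, concentrated in degree $c$, a \emph{cell of dimension $c$}. A system is \emph{built from} a given collection if it lies in the closure of that collection under homotopy colimits and extensions.

\begin{definition}
The cell $H^{a,b}[c]$ is \emph{admissible} if $1\leq c<r$, $a+b\leq 3c$, and one of the following holds:
\begin{itemize}
\item[(i)] $a-b\leq -2$;
\item[(ii)] $|a-b|=1$ and $c\geq n-1$.
\end{itemize}
It is \emph{balanced} if $c\geq 1$ and $a=b\leq c$. A system is \emph{negligible} if it is built from admissible cells and $r$-connective systems. It is \emph{tame} if it is built from admissible cells, balanced cells, and $(r-1)$-connective systems.
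\end{definition}

There are finitely many admissible cells, and they all have $a\neq b$. Negligible systems are tame, and tame systems are $1$-connective. We will use the following two properties.

\begin{itemize}
\item[(N1)] If a group acts on a negligible system, then the homotopy orbits are negligible. If $N\to N'$ is $r$-connected, then $N$ is negligible if and only if $N'$ is, since the fiber is $r$-connective.
\item[(N2)] Tensor products of negligible systems are negligible. If $E$ is an admissible cell of dimension $c$, $N$ is tame and $p\geq 1$, then $E\otimes N^{\otimes p}$ is built from admissible cells of dimension $>c$ and $r$-connective systems.
\end{itemize}
For (N2) it suffices to check that the product of an admissible cell with an admissible or balanced cell is admissible or $r$-connective. A balanced factor does not change $a-b$. Two cells of type (i) have a product with $a-b\leq-4$. One cell of each type gives $a-b\leq -1$ and $c\geq n-1$. Two cells of type (ii) give $c\geq r$.

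\subsection{A formal comparison theorem}

\begin{definition}
The space $Z$ has the \emph{vanishing property} if $C_*(Z;N)$ is $r$-connective for every negligible system $N$, or equivalently, for every admissible cell. A map $f\colon Z'\to Z$ over $B\GL_g(\ZZ)$ is \emph{tame}, respectively \emph{negligible}, if this holds for the system $z'\mapsto \widetilde C_*(\hofib_{f(z')}f)$ on $Z'$.
\end{definition}

We impose the condition on $Z'$ because there the fibers have natural base points.

\begin{theorem}\label{formal}
Let $f\colon Z'\to Z$ be tame. Then $Z$ has the vanishing property if and only if $Z'$ does. If they have it and $f$ is negligible, then $f$ is homologically $r$-connected.
\end{theorem}

\begin{proof}
Let $N$ be the system on $Z$ of reduced chains of the fibers. It is $1$-connective. We omit $f^*$ from the notation. For each system $E$ on $Z$ there is a cofiber sequence
\begin{equation}\label{cofiber}
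C_*(Z;E\otimes N)\to C_*(Z';E)\to C_*(Z;E).
\end{equation}
This implies:
\begin{itemize}
\item[$(*)$] If $C_*(Z';E\otimes N^{\otimes p})$ is $k$-connective for all $p\geq0$, then so is $C_*(Z;E)$.
\end{itemize}
Indeed, $C_*(Z;E\otimes N^{\otimes p})$ is $k$-connective for large $p$ when $E$ is bounded below, as it will be. By \eqref{cofiber} and downward induction, it is $k$-connective for all $p$.

Suppose that $Z'$ has the vanishing property. By (N2), we may apply $(*)$ with $k=r$ to each admissible cell $E$, so $Z$ has the vanishing property. If $f$ is negligible, we may also apply $(*)$ to $E=N$. Then $C_*(Z;N)$ is $r$-connective, and \eqref{cofiber} for $E=\ZZ$ gives the last assertion.

Now suppose that $Z$ has the vanishing property and $Z'$ does not. Let $k<r$ be minimal such that $H_k(Z';E)\neq0$ for some admissible cell $E$, and choose such an $E$ of maximal dimension. By (N2), $C_*(Z';E\otimes N^{\otimes p})$ is $(k+1)$-connective for all $p\geq 1$. By $(*)$, so is $C_*(Z;E\otimes N)$. Since $C_*(Z;E)$ is $r$-connective, \eqref{cofiber} gives $H_k(Z';E)=0$, a contradiction.
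\end{proof}

\subsection{Recognizing negligible maps}

\begin{lemma}\label{infloop}
Let $E$ be a system of $1$-connective spectra. If $C_*(E)$ is negligible, then so is $\widetilde C_*(\Omega^\infty E)$. If $C_*(E)$ is built from balanced cells, then $\widetilde C_*(\Omega^\infty E)$ is tame.
\end{lemma}

\begin{proof}
The Goodwillie tower of $\Sigma^\infty\Omega^\infty E$ is natural in $E$ and has layers $(E^{\wedge p})_{h\Sigma_p}$. The map to its $p$-th stage has $(p+1)$-connective fiber \cite{AK, Go}. Hence $\widetilde C_*(\Omega^\infty E)$ is built from the tensor powers $C_*(E)^{\otimes p}$, $p\geq1$, and an $r$-connective system. Now use (N2), or the fact that products of balanced cells are balanced.
\end{proof}

\begin{lemma}\label{loop}
Let $f\colon Z'\to Z$ have connected fibers $F$, regarded as a system of pointed spaces on $Z'$. Suppose there is a natural pointed $(r-1)$-connected map $\Omega F\to\Omega^\infty E$, where $E$ is $(n-1)$-connective and $C_*(E)[1]$ is negligible. Then $f$ is negligible.
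\end{lemma}

\begin{proof}
The hypotheses imply that $F$ is $(n-1)$-connected. In the natural zigzag
\[
\Sigma^\infty F\longleftarrow \Sigma\Sigma^\infty\Omega F\longrightarrow \Sigma\Sigma^\infty\Omega^\infty E\longrightarrow \Sigma E
\]
the outer maps are therefore $(2n-1)$-connected, and the middle map is $r$-connected. Apply (N1).
\end{proof}

For the next lemma, suppose that we are given the following data, naturally on $Z$:
\begin{itemize}
\item[(a)] A pair $(P,P_0)$ of $\Sigma_k$-spaces with $P$ simply connected. Up to equivalence, $P$ is obtained from $P_0$ by attaching finitely many free cells, and the cohomology of $(P_{h\Sigma_k},(P_0)_{h\Sigma_k})$ with any local coefficients vanishes above degree $e$.
\item[(b)] An equivariant fibration over $P$ with a section. Its fiber $R$ is $(l-1)$-connected, where $l\geq2$, and $H_q(R)=0$ for $l<q<l'$.
\end{itemize}
Let $\Gamma$ be the space of equivariant sections which agree with the given one over $P_0$.

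\begin{lemma}\label{sections}
There is a system $E$ of $(l-e)$-connective spectra with a natural $(2l-1-e)$-connected map $\Gamma\to\Omega^\infty E$ and a natural $(l'-e)$-connected map
\[
C_*(E)\longrightarrow \big(C^{*}(P,P_0;H_lR)[l]\big)_{h\Sigma_k}.
\]
Here $j$-cochains are placed in degree $-j$ before shifting.
\end{lemma}

\begin{proof}
Let $E'$ be the spectrum of sections, relative to $P_0$, of the fiberwise suspension spectrum, and let $E=(E')^{h\Sigma_k}$. The map $R\to QR$ is $(2l-1)$-connected, so obstruction theory gives the connectivities of $E$ and of $\Gamma\to\Omega^\infty E$. By (a), $E'$ is a finite extension of induced $\Sigma_k$-spectra. So the norm map $E'_{h\Sigma_k}\to E$, which is natural, is an equivalence. Finiteness also gives $C_*(E')\simeq C^*(P,P_0;\widetilde C_*R)$. Finally, the truncation $\widetilde C_*R\to H_lR[l]$ has $l'$-connective fiber.
\end{proof}

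\subsection{General linear groups}
Let $\GL_g(\Sph)$ be the space of self-equivalences of a wedge of $g$ sphere spectra, and let $A(*)=\Omega^\infty\bA(*)$.

\begin{proposition}\label{GL}
For sufficiently large $g$, the space $B\GL_g(\Sph)$ has the vanishing property, and its canonical map to the corresponding component of $A(*)$ is homologically $r$-connected.
\end{proposition}

\begin{proof}
Let $\cP$ be the category of finitely generated free abelian groups, and let $B\colon\cP^{\mathrm{op}}\times\cP\to\mathrm{Ab}$ have finite degree in each variable. We use two known results. First, for each $j$ the groups $H_j(\GL_g(\ZZ);B(\ZZ^g,\ZZ^g))$ stabilize as $g\to\infty$ \cite{Dw, vdK}. Second, the stable groups all vanish if the Hochschild homology $HH_*(\cP;B)$ vanishes. This follows from Scorichenko's identification of stable $K$-theory with $HH_*(\cP;B)$; see \cite{FP, Dj}.

For the coefficients $H^{a,b}$, the Hochschild homology is $\mathrm{Tor}^{\cP}_*\big(((-)^\vee)^{\otimes b},(-)^{\otimes a}\big)$. It vanishes for $a\neq b$ by Pirashvili's lemma: Tor between a tensor product of $k$ reduced functors and a functor of degree $<k$ is zero. (The sum--diagonal adjunction replaces the latter functor by its $k$-th cross effect.) As there are finitely many admissible cells, $B\GL_g(\ZZ)$ has the vanishing property for large $g$.

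The Postnikov tower of $B\GL_g(\Sph)$ starts with $B\GL_g(\ZZ)$, and its successive pointed fibers are $K(H^{1,1}\otimes\pi_i\Sph,i+1)$ for $i\geq1$. The chains of the corresponding Eilenberg--Mac\,Lane spectrum are the tensor product of $H^{1,1}$ with a constant $(i+1)$-connective complex, so they are built from balanced cells. By Lemma \ref{infloop} each map in the tower is tame. So is the map from $B\GL_g(\Sph)$ to its $r$-th stage, whose fibers are $r$-connected. Theorem \ref{formal} gives the first claim.

The second claim holds in the colimit over $g$, by the plus construction description of $A(*)$ \cite[Sections 2.2--2.3]{Wa2}. It remains to see that each homology group stabilizes. By induction, this holds for every Postnikov stage and all coefficients $B$ of finite degree. Indeed, the coefficients $H_q(K(H^{1,1}\otimes\pi_i\Sph,i+1);B)$ in the Serre spectral sequence again come from bifunctors of finite degree, by the K\"unneth theorem.
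\end{proof}

\section{Framed Handlebodies and $A$-Theory}

\subsection{Moduli spaces and their characteristics}\label{moduli}
For any $d$, let $\bF_d=\Omega\BCobSp(\RR^d\to *)$ be the connective spectrum associated in \cite{RS} with the cobordism category of framed topological $d$-manifolds with boundary. The assembly map of a point is an equivalence, so here $\overline\tau^\%$ is the $A$-theory characteristic
\[\tau_d\colon\bF_d\to\bA(*).\]
By Genauer's theorem \cite{Ge}, the smooth analogue of $\bF_d$ is the sphere spectrum. Forgetting smooth structures gives a map $u\colon\Sph\to\bF_d$. Since $D^d$ has Euler characteristic $1$, its class generates $\pi_0\Sph$, and $\tau_du$ is the unit of $\bA(*)$. We write $\Wh$ for the cofiber of the unit and $\bF_d/\Sph$ for the cofiber of $u$. The unit is an isomorphism on $\pi_0$ and $\pi_1$, so
\[\Phi=\hofib(QS^0\to A(*))=\Omega^{\infty+1}\Wh\]
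is connected.

For the rest of this section $d=2n+1$ with $n\geq4$, and $g$ is sufficiently large. Let
\[V=\natural^g(S^n\times D^{n+1}),\qquad U=\operatorname{int}V,\qquad Y=\textstyle\bigvee^gS^n\simeq V.\]
We fix a framing of $V$ and a disc $D=D^{2n}\subset\partial V$. We consider the following homotopy quotients of spaces of framings, always taking the component of the given framing:
\begin{itemize}
\item[(i)] $\cM$: framings of $V$ modulo all diffeomorphisms, with no boundary condition;
\item[(ii)] $\cM^D$: the same, with framings and diffeomorphisms fixed on $D$;
\item[(iii)] $\cM^t$: topological framings modulo all homeomorphisms of $V$;
\item[(iv)] $\cE$: framings of $U$ modulo the homotopy invertible elements of $\Emb(U,U)$.
\end{itemize}
Thus $\cE=B\Aut(U)$ in the $\infty$-category of framed smooth $d$-manifolds and framed embeddings. All these spaces lie over $B\GL_g(\ZZ)$ through $H=H_n(V)$.

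Regarding a framed manifold as a cobordism from $\varnothing$ to $\varnothing$ gives the first two vertical maps in
\begin{equation}\label{squares}
\vcenter{\xymatrix{
\cM\ar[r]\ar[d] & \cM^t\ar[r]\ar[d] & B\hAut(Y)\ar[d]^{X\mapsto[X_+]}\\
QS^0\ar[r]^-u & \Omega^\infty\bF_d\ar[r]^-{\tau_d} & A(*).
}}
\end{equation}
The left square commutes up to homotopy by construction. The right square does so because $\tau$ takes a manifold bundle to its $A$-theory characteristic \cite[Subsection 3.2]{RS}. We fix such homotopies, and write $Q_\chi S^0$ and $A_\chi(*)$ for the components which are hit. The top composite factors through $\cE$.

\begin{theorem}[Botvinnik--Perlmutter]\label{BP}
For $n\geq4$ and large $g$, the map $\cM^D\to Q_\chi S^0$ is homologically $r$-connected.
\end{theorem}

This is \cite[Theorem A*, Corollary B*]{BP} for the tangential structure $EO(d)\to BO(d)$, with homological stability from \cite{Pe}. The map in \cite{BP} regards $V$ as an endomorphism of $D^{2n}$ in the smooth cobordism category. Capping off both ends with discs identifies it with our map, up to translation.

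Let $\cC(M)$ denote the group of smooth concordances of $M$.

\begin{lemma}[Morlet]\label{Morlet}
The map $B\cC(D)\to B\cC(\partial V)$ is $(2n-4)$-connected.
\end{lemma}

\begin{proof}
We obtain $\partial V$ from $D$ by attaching handles of index $n$ and one handle of index $2n$. Each attachment $N'\subset N$ gives a fiber sequence $\cC(N')\to\cC(N)\to CE(K,N)$, where the base is the space of concordance embeddings of the cocore $K$. It suffices to show that this base is $(2n-5)$-connected.

We use Morlet's disjunction lemma \cite{BLR} in the form of \cite[Corollary 4.6]{KRW}: for a neat disc of codimension $k\geq3$ in a $c$-connected manifold, the fiber of the map from embeddings to block embeddings is $\min(2k-5,k+c-3)$-connected. Block concordance embeddings form a contractible space. So $CE(K,N)$ is the total space of a fibration whose base and fiber are these fibers for $K\subset N$ and for $K\times I\subset N\times I$. In both cases $k\geq n$ and $c=n-1$.
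\end{proof}

\begin{lemma}\label{fibers}
\textup{(a)} The fiber of $\cM\to\cE$ is $B\cC(\partial V)$, and $\pi_1\cE$ acts trivially on its homology in degrees $\leq r-2$. In particular, this map is tame.

\textup{(b)} The map $\cM^D\to\cM$ is negligible.
\end{lemma}

\begin{proof}
We begin with (b). The fiber $R$ is the space of embeddings $D\to\partial V$ together with a path from the induced framing to the standard one. Embeddings of $D$ are equivalent to tangent frames of $\partial V$, so $R$ is the fiber of the Gauss map $\partial V\to O(2n+1)/O(2n)=S^{2n}$. Hence $R\to\partial V$ is $(2n-1)$-connected, and the only reduced homology of $R$ below degree $r$ is $H_n(\partial V)$. This group is naturally an extension of $H$ by $H_{n+1}(V,\partial V)\cong H^\vee$, and the cells $H^{1,0}[n]$ and $H^{0,1}[n]$ are admissible.

For (a), let $V'\subset U$ be the complement of an open collar of $\partial V$. Restriction gives $\Emb(U,U)\simeq\Emb(V',U)$. If an embedding of $V'$ is a homotopy equivalence, then its complement in $V$ is a simply connected $h$-cobordism, hence a product. So $\Diff(V)$ hits every invertible component of $\Emb(U,U)$. By isotopy extension, the fiber of $\Diff(V)\to\Emb(V',U)$ is the group $\cC(\partial V)$ of diffeomorphisms of the collar. This identifies the fiber of $\cM\to\cE$.

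Over $\cM^D$, the system $B\cC(\partial V)$ receives a map from the constant system $B\cC(D)$. By Lemma \ref{Morlet} this map is surjective on homology in degrees $\leq 2n-4=r-2$. The maps $\pi_1\cM^D\to\pi_1\cM\to\pi_1\cE$ are surjective because the fibers are connected, so the action is trivial in these degrees. Finally, a constant abelian group in degree $q\geq1$ is built from the balanced cell $H^{0,0}[q]$.
\end{proof}

\subsection{Framed self-embeddings}
Let $U[k]$ be the Fulton--MacPherson completion of the space of $k$ ordered points in $U$, in which points may collide but do not escape to infinity. It is simply connected. By excision, $(U[k],\partial U[k])$ has the equivariant cohomology of $(U^k,\Delta)\simeq(Y^k,\Delta)$, where $\Delta$ is the fat diagonal. So both pairs satisfy hypothesis (a) of Lemma \ref{sections} with $e=kn$. For $k=2$, the nonzero cohomology groups are
\begin{equation}\label{two}
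H^{2n}(U^2,\Delta)=H^{0,2},\qquad H^n(U^2,\Delta)\cong H^{0,1}.
\end{equation}
For $k=3$, the fat diagonal of $Y^3$ has dimension $2n$, so
\begin{equation}\label{three}
H^{3n}(U^3,\Delta)=H^{0,3},\qquad H^j(U^3,\Delta)=0\ \text{ for all other }j>2n+1.
\end{equation}

We recall two facts about the embedding calculus tower $\Emb(U,U)\to T_k$.
\begin{itemize}
\item[(E1)] Since $V$ has handles of index $\leq n$, the map to $T_k$ has connectivity $k(d-n-2)+1-n=(k-1)(n-1)$ \cite[Corollary 2.5]{GW}, \cite{GK}.
\item[(E2)] $T_1$ is the space of bundle maps $TU\to TU$. For $k\geq2$, a point of $T_{k-1}$ determines a square
\[
\xymatrix{
\partial U[k]\ar[r]\ar[d] & U[k]\ar[d]\\
U[k]\ar[r]\ar@{-->}[ur] & \holim_{I\subsetneq\{1,\dots,k\}}U[I],
}
\]
and the fiber of $T_k\to T_{k-1}$ is the space of $\Sigma_k$-equivariant fillers, naturally in $U$. See \cite[Theorem 9.2]{We1}, and \cite{Tu, KK} for the functorial formulation.
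\end{itemize}
The framing defines a map $\Map(U,U)\to T_1$. Pulling the tower back along it gives a tower $T_k^{\mathrm{fr}}$ for framed embeddings, with the same connectivities and fibers, and with $T_1^{\mathrm{fr}}=\Map(U,U)$.

The fibers of $T_2\to T_1$ are not connected, so Lemma \ref{loop} does not apply to them. We isolate their low-dimensional part by means of a self-intersection invariant, in the spirit of Haefliger's metastable theory and of \cite{KW}.

\begin{construction}
Let $\Sigma_2$ act antipodally on $S^{d-1}$, and let $S^d$ be the unreduced suspension, with fixed points $0$ and $\infty$. We define two $\infty$-categories.

An object of $\cH$ is a space $X$ with a homotopy pushout square of $\Sigma_2$-spaces
\begin{equation}\label{pushout}
\vcenter{\xymatrix{
X\times S^{d-1}\ar[r]\ar[d]_{\mathrm{pr}} & P\ar[d]\\
X\ar[r]^-\Delta & X\times X.
}}
\end{equation}
A morphism is a map $X\to X'$ with an extension to a map of such squares.

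An object of $\cQ$ is a space $X$ with an equivariant map of pairs $q\colon(X\times X,\Delta)\to(S^d,0)$. A morphism is a map $f\colon X\to X'$ with an equivariant homotopy $q'\circ(f\times f)\simeq q$ relative to $\Delta$.

A framed manifold $U$ defines an object of $\cH$ with $P=U[2]$, whose boundary is identified with $U\times S^{d-1}$ by the framing. This is functorial for framed embeddings. There is also a functor $\cH\to\cQ$: map the span $X\leftarrow X\times S^{d-1}\to P$ to the span $\{0\}\leftarrow S^{d-1}\to\{\infty\}$ and take homotopy pushouts. We obtain maps over $B\GL_g(\ZZ)$,
\begin{gather*}
\cE\xrightarrow{f_1}B\Aut_\cH(U)\xrightarrow{f_2}B\Aut_\cQ(U)\xrightarrow{f_3}B\hAut(Y),\\
B\hAut(Y)\xleftarrow{f_4}B\hAut_*(Y)\xrightarrow{f_5}B\GL_g(\Sph),
\end{gather*}
where $f_4$ forgets the base point and $f_5$ is induced by $\Sigma^{-n}\Sigma^\infty$.
\end{construction}

\begin{proposition}\label{tower}
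The maps $f_1,\dots,f_5$ are negligible.
\end{proposition}

\begin{proof}
Suppose that a functor is bijective on $\pi_0$ of the endomorphisms of an object. Then the induced map on $B\Aut$ has connected fibers, and their loop spaces are naturally the fibers, over the identity, of the map of endomorphism spaces. We use this for $f_1$, $f_2$ and $f_5$.

\emph{The map $f_1$.} By (E2) for $k=2$, we have $\End_\cH(U)\simeq T_2^{\mathrm{fr}}$. By (E1), the map from framed embeddings to this space is bijective on $\pi_0$, and its fiber over the identity maps $(2n-2)$-connectedly to the fiber $\Gamma$ of $T_3\to T_2$. By (E2), $\Gamma$ is a space of sections over $(U[3],\partial U[3])$. The fiber $R$ of the fibration in question is the total fiber of the cube $I\mapsto U[I]$.

Equivalently, $R$ is the total fiber of the square formed by the complements in $U$ of the subsets of $\{x_1,x_2\}$. This square is obtained from $Y\vee S^{2n}\vee S^{2n}$ by collapsing either or both of the spheres $S^{2n}$. By the Hilton--Milnor theorem, $\pi_*R$ is the sum of the homotopy groups of the spheres indexed by those basic Whitehead products which involve both of them. The first such sphere has dimension $4n-1$, and all others have dimension $\geq5n-2$. So Lemma \ref{sections} applies with $e=3n$, $l=4n-1$ and $l'=5n-2$. The system $H_lR=\ZZ$ is constant, because the framing orients the two spheres.

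The resulting spectrum $E$ is $(n-1)$-connective. By \eqref{three}, there is an $r$-connected map $C_*(E)[1]\to(H^{0,3}[n])_{h\Sigma_3}$. As $H^{0,3}[n]$ is admissible, Lemma \ref{loop} applies.

\emph{The map $f_2$.} Let $P=U[2]$, and let $P'=\hofib_\infty(q\colon U\times U\to S^d)$. Since $q$ takes the value $\infty$ on $P$, there is a natural map $P\to P'$ over $U\times U$.

Fix $f\colon U\to U$. An extension of $f$ to a morphism in $\cH$ is an equivariant lift of
\[P\to U\times U\xrightarrow{f\times f}U\times U\]
to $P$, prescribed on $\partial P$. Since \eqref{pushout} is a homotopy pushout, a homotopy on $U\times U$ relative to $\Delta$ is the same as a homotopy on $P$ relative to $\partial P$. So an extension of $f$ to a morphism in $\cQ$ is such a lift to $P'$. Consequently the fibers of $\End_\cH(U)\to\End_\cQ(U)$ are spaces of equivariant sections over $(P,\partial P)$, with fiber $R=\hofib(P\to P')$.

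Let $G$ be the fiber of $P\to U\times U$. It is simply connected by general position, and $R=\hofib(G\to\Omega S^d)$. Pull \eqref{pushout} back to a point of $U\times U$ and take the cofibers of the vertical maps. This gives a natural equivalence
\[\Sigma G\simeq(\Omega U)_+\wedge S^d,\]
under which the adjoint map $\Sigma G\to S^d$ is the projection. Below degree $4n-2$, the reduced homology of $G$ is therefore $\ZZ$ in degree $2n$ and $H_{n-1}(\Omega U)=H$ in degree $3n-1$. The first group maps isomorphically to $H_{2n}(\Omega S^d)$, and the next nonzero homology of $\Omega S^d$ is in degree $4n$. By the Serre exact sequence, Lemma \ref{sections} applies with $e=2n$, $l=3n-1$, $l'=4n-2$ and $H_lR=H$.

In particular, all the section spaces are nonempty and $(n-2)$-connected, so the map of endomorphism spaces is bijective on $\pi_0$. For the fiber over the identity, $E$ is $(n-1)$-connective. By \eqref{two}, there is an $r$-connected map $C_*(E)[1]\to(H^{1,2}[n])_{h\Sigma_2}$. As $H^{1,2}[n]$ is admissible, Lemma \ref{loop} applies.

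\emph{The map $f_3$.} The space of equivariant maps $(X\times X,\Delta)\to(S^d,0)$ is connected for $X\simeq Y$, since $2n<d$. It is thus the fiber of $f_3$ over $X$. Lemma \ref{sections}, with $e=2n$, $l=d$ and $l'=\infty$, gives a $(2n+1)$-connected map from this fiber to $\Omega^\infty E$, where $E$ is $1$-connective. By \eqref{two}, $C_*(E)$ is the homotopy orbits of an extension of the admissible cells $H^{0,2}[1]$ and $H^{0,1}[n+1]$. Apply Lemma \ref{infloop} and (N1).

\emph{The map $f_4$.} The fiber over $X$ is $X$, with reduced chains $H^{1,0}[n]$.

\emph{The map $f_5$.} Stabilization is bijective on pointed homotopy classes of self-maps of $Y$. The second Goodwillie approximation of the identity functor lies in a natural fiber sequence
\[P_2X\to QX\to Q\big((X\wedge X)_{h\Sigma_2}\big),\]
and $X\to P_2X$ is $(3n-2)$-connected when $X$ is $(n-1)$-connected \cite{Go}. For $X\simeq Y$, the fiber of $\Map_*(X,X)\to\Map_*(X,QX)$ through the identity therefore has a natural $(2n-2)$-connected map to
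\[\Omega\Map_*\big(X,Q((X\wedge X)_{h\Sigma_2})\big)=\Omega^\infty E.\]
Here $E$ is $(n-1)$-connective and $C_*(E)[1]\simeq(H^{2,1}[n])_{h\Sigma_2}$. As $H^{2,1}[n]$ is admissible, Lemma \ref{loop} applies.
\end{proof}

\begin{corollary}\label{homology}
For large $g$, the maps $\cE\to A_\chi(*)$ and $\cM\to Q_\chi S^0$ are homologically $r$-connected.
\end{corollary}

\begin{proof}
Start with Proposition \ref{GL}, and apply Theorem \ref{formal} in turn to $f_5,f_4,f_3,f_2,f_1$, then to $\cM\to\cE$, and finally to $\cM^D\to\cM$. This is allowed by Proposition \ref{tower} and Lemma \ref{fibers}. All the spaces involved have the vanishing property, and the maps $f_i$ and $\cM^D\to\cM$ are homologically $r$-connected. Theorem \ref{BP} now gives the second claim.

On $B\hAut_*(Y)$, the additivity theorem gives
\[[X_+]=1+(-1)^n[\Sigma^{-n}\Sigma^\infty X]\]
as maps to $A(*)$. So $B\hAut_*(Y)\to A_\chi(*)$ is the composite of $f_5$, the map of Proposition \ref{GL}, and an equivalence of components. The first claim follows.
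\end{proof}

\subsection{Concordances of even-dimensional discs}
The outer square of \eqref{squares} and Lemma \ref{fibers} give a map of fiber sequences
\[
\xymatrix{
B\cC(\partial V)\ar[r]\ar[d] & \cM\ar[r]\ar[d] & \cE\ar[d]\\
\Phi\ar[r] & Q_\chi S^0\ar[r] & A_\chi(*).
}
\]
Let $\kappa\colon B\cC(D^{2n})\to\Phi$ be the restriction of the left vertical map. Let $\Phi^t$ be the fiber of $\Omega^\infty\tau_d$, so that $u$ induces a map $\Phi\to\Phi^t$.

\begin{theorem}\label{disc}
Let $n\geq4$. The map $\kappa$ is $(2n-4)$-connected, and its composite with $\Phi\to\Phi^t$ is null-homotopic. In particular,
\[\pi_i\,\cC(D^{2n})\cong\pi_{i+2}\Wh\qquad\text{for }0\leq i\leq2n-6.\]
\end{theorem}

\begin{proof}
Let $\cM'\to\cE$ be the pullback of $Q_\chi S^0\to A_\chi(*)$. These are principal fibrations with connected fiber $\Phi$, so the fundamental groups of the bases act trivially on $H_*(\Phi)$. By Corollary \ref{homology} and the Serre spectral sequence, $\cM'\to Q_\chi S^0$ is homologically $r$-connected. The same holds for $\cM\to Q_\chi S^0$, so $H_j(\cM',\cM)=0$ for $j<r$.

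Put $L_q=H_q(\Phi,B\cC(\partial V))$ and consider the spectral sequence
\[H_p(\cE;L_q)\Longrightarrow H_{p+q}(\cM',\cM).\]
Suppose that $q$ is minimal with $L_q\neq0$, and that $q<r$. Then $H_0(\cE;L_q)=0$, that is, $IL_q=L_q$ for the augmentation ideal $I$ of $\ZZ[\pi_1\cE]$. But $L_q$ is an extension of a submodule of $H_{q-1}(B\cC(\partial V))$ by a quotient of $H_q(\Phi)$. Both are trivial modules, by Lemma \ref{fibers}(a) for the former. So $I^2L_q=0$, a contradiction. Thus $L_q=0$ for $q<r$.

By Lemma \ref{Morlet}, $\kappa$ is homologically $(2n-4)$-connected. Its source is simply connected by Cerf's theorem \cite{Ce}. Hence $H_1(\Phi)=0$, and the infinite loop space $\Phi$ is simply connected as well. So $\kappa$ is $(2n-4)$-connected.

By \eqref{squares}, the composite $B\cC(\partial V)\to\Phi\to\Phi^t$ factors through the map
\[B\cC(\partial V)\longrightarrow\hofib(\cM^t\to B\hAut(Y)).\]
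This map glues a bundle of collars to the constant framed manifold $V'$ and extends the framing over the collars, which is a contractible choice. The inclusion of $V'$ trivializes the underlying fibration. The construction works equally for topological collars, so the map factors through the classifying space $B\cC^{\Top}(\partial V)$ of topological concordances. Its restriction to $B\cC(D^{2n})$ then factors through $B\cC^{\Top}(D^{2n})$, which is contractible by the Alexander trick.
\end{proof}

\section{The Connectivity Theorem}

\subsection{The framed topological cobordism category}
We now allow $d$ to have either parity. Write $\Theta_m=\Top(m+1)/\Top(m)$, which contains $S^m=O(m+1)/O(m)$. For $m\geq5$, smoothing theory shows that the pair $(\Theta_m,S^m)$ is $(m+1)$-connected, and that
\begin{equation}\label{smoothing}
\pi_i\,\cC(D^m)\cong\pi_{i+m+2}(\Theta_m,S^m)\qquad(i\geq0);
\end{equation}
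see \cite[Essay V]{KS} and \cite{BL}. The next proposition is a direct consequence of this and \cite{GLK}.

\begin{proposition}\label{source}
For $d\geq6$, there is an equivalence $\bF_d\simeq\Sigma^{1-d}\Sigma^\infty\Theta_{d-1}$. Moreover, $\pi_j(\bF_d/\Sph)=0$ for $j\leq1$, and
\[\pi_j(\bF_d/\Sph)\cong\pi_{j-2}\,\cC(D^{d-1})\qquad\text{for }2\leq j\leq d-3.\]
\end{proposition}

\begin{proof}
By the proof of \cite[Proposition 3.5]{RS}, $\bF_d$ is the connective cover of the spectrum $\Psi_\partial(d)$ of framed topological $d$-manifolds with boundary. Taking boundaries gives a cofiber sequence \cite[Subsection 7.4]{GLK}
\[\Psi(d)\to\Psi_\partial(d)\to\Psi(d-1).\]
The outer terms are the spectra of framed $d$-manifolds without boundary, and of $(d-1)$-manifolds without boundary with a framing of $TM\oplus\epsilon$. In dimensions other than $4$, such a spectrum is the Thom spectrum of the inverse of the tangential structure \cite[Theorem B and its proof]{GLK}. The two structures are stably trivial bundles over a point and over $\Theta_{d-1}$. So the sequence takes the form
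\[\Sph^{-d}\to\Psi_\partial(d)\to\Sigma^{1-d}\Sigma^\infty_+\Theta_{d-1}\xrightarrow{\delta}\Sph^{1-d}.\]
The smooth and topological framed versions of $\Psi(d)$ agree \cite[Section 6]{GLK}. Hence the first map factors through the smooth version $\Sph$ of $\Psi_\partial(d)$, and is null-homotopic. It follows that $\delta$ is surjective on $\pi_{1-d}\cong\ZZ$, so it is an equivalence on the summand given by a point of $\Theta_{d-1}$. Thus $\Psi_\partial(d)\simeq\Sigma^{1-d}\Sigma^\infty\Theta_{d-1}$. This spectrum is connective, so it is $\bF_d$.

The inclusion $S^{d-1}\subset\Theta_{d-1}$ represents a generator of $\pi_0\bF_d\cong\ZZ$. So does $u$, because $\tau_du$ is the unit. Therefore
\[\pi_j(\bF_d/\Sph)\cong\pi^s_{j+d-1}(\Theta_{d-1},S^{d-1}).\]
Both spaces are $(d-2)$-connected. By the Freudenthal theorem, the stable and unstable relative groups agree in degrees $\leq2d-4$. Now apply \eqref{smoothing}.
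\end{proof}

\subsection{The excisive $A$-theory characteristic}
For $d\geq9$, put
\[
c(d)=\begin{cases}d-4&\text{if $d$ is odd,}\\ \lfloor(d+1)/3\rfloor&\text{if $d$ is even.}\end{cases}
\]

\begin{theorem}\label{main}
Let $d\geq9$.
\begin{itemize}
\item[(a)] For every numerable $\RR^d$-bundle $\xi$ over a space $X$, the map
\[\overline\tau^\%(\xi)\colon\Omega\BCobSp(\xi)\to\bA^\%(X)\]
is $c(d)$-connected.
\item[(b)] For every family $\theta$ of $\RR^d$-bundles over a CW complex of dimension $\leq b$, the map
\[\tau^\%(\theta)\colon\Omega\BCobSp^\&(\theta)\to(\overline\bA^\%)^\&(\theta)\]
of \cite[Theorem 3.6]{RS} is $(c(d)-b)$-connected.
\item[(c)] If $d$ is even, then $\tau_d$ is moreover surjective on $\pi_j$ for $j\leq d-5$.
\end{itemize}
\end{theorem}

\begin{proof}
We first show that $\tau_d$ is $c(d)$-connected. It has the same cofiber as the induced map $t_d\colon\bF_d/\Sph\to\Wh$, so we may consider $t_d$ instead. Its source and target have no homotopy in degrees $\leq1$. The groups $\pi_j\Wh$ are finitely generated \cite{Dw}, and a surjection between isomorphic finitely generated abelian groups is bijective.

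Let $d=2n+1$. In the exact sequence
\[\pi_j(\bF_d/\Sph)\xrightarrow{t_d}\pi_j\Wh=\pi_{j-1}\Phi\longrightarrow\pi_{j-1}\Phi^t,\]
the second map is zero for $j\leq2n-3=d-4$, by Theorem \ref{disc}. So $t_d$ is surjective in these degrees. For $2\leq j\leq d-5$, Proposition \ref{source} and Theorem \ref{disc} give
\[\pi_j(\bF_d/\Sph)\cong\pi_{j-2}\,\cC(D^{2n})\cong\pi_j\Wh.\]
Hence $t_d$ is bijective in these degrees, and it is $(d-4)$-connected.

Let $d$ be even. The map $\tau_{d-1}$ factors through $\tau_d$ by taking products with $[0,1]$ \cite[Subsection 3.2]{RS}, and this operation preserves the class of the disc. By the odd case, $\tau_d$ and $t_d$ are surjective on $\pi_j$ for $j\leq d-5$. This proves (c). Note that $c(d)\leq d-5$.

Igusa's theorem \cite{Ig} states that $\cC(M)\to\cC(M\times I)$ is $k$-connected if $\dim M\geq\max(2k+7,3k+4)$. For even $d\geq10$, this applies to $M=D^{d-1}$ and $k=c(d)-2$. So for $2\leq j<c(d)$ we have
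\[\pi_j(\bF_d/\Sph)\cong\pi_{j-2}\,\cC(D^{d-1})\cong\pi_{j-2}\,\cC(D^d)\cong\pi_j\Wh,\]
and again $t_d$ is bijective in these degrees.

The source and target of $\overline\tau^\%$ are homotopy invariant and preserve homotopy colimits \cite[Propositions 3.4 and 3.5]{RS}. Every $\xi$ is weakly equivalent to a homotopy colimit of bundles over contractible spaces. So the cofiber of $\overline\tau^\%(\xi)$ is a homotopy colimit of copies of the cofiber of $\tau_d$, and it is $(c(d)+1)$-connective. This proves (a).

The map in (b) is obtained by applying $\overline\tau^\%$ fiberwise and taking sections over the base. This lowers the connectivity by at most $b$.
\end{proof}

Since $c(d)\to\infty$, we obtain the conjecture, together with the consequence anticipated in \cite{RS}.

\begin{corollary}\label{assembly}
Conjecture 3.8 of \cite{RS} holds. For every numerable $\RR^d$-bundle $\xi$ over $X$, where $d\geq0$, the map
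\[\tau\colon\hocolim_m\,\Omega\BCobSp(\xi\oplus\epsilon^m)\to\bA(X)\]
is equivalent to the assembly map $\bA^\%(X)\to\bA(X)$.
\end{corollary}

\begin{proof}
The source is excisive in $\xi$. By Theorem \ref{main}, the map is an equivalence when $X$ is a point. These two properties characterize the assembly map.
\end{proof}

\subsection{Upper bounds}

\begin{proposition}\label{sharp}
Let $d\geq25$. Then $\overline\tau^\%(\xi)$ is rationally $(d-4)$-connected for every $\xi$. On the other hand, $\tau_d$ is not rationally injective on $\pi_{d-3}$ if $d$ is even, and not rationally injective on $\pi_{d+4}$ if $d$ is odd. In particular, $\tau_d$ is not $(d+5)$-connected.
\end{proposition}

\begin{proof}
All groups in this proof are rationalized, and $\QQ[k]$ denotes a copy of $\QQ$ in degree $k$. By \cite{Wa2} and Borel's calculation \cite{Bo},
\[\pi_*\bA(*)=K_*(\ZZ)=\QQ[0]\oplus\textstyle\bigoplus_{i\geq1}\QQ[4i+1].\]
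By \cite[Theorem C]{KRW}, there are rationally $(5n-5)$-connected maps
\begin{align*}
B\STop(2n)&\to B\STop\times K(\QQ,2n),\\
B\STop(2n+1)&\to B\STop\times K(\QQ,4n)\times\textstyle\prod_{i\geq1}K(\QQ,2n+4i+2),
\end{align*}
whose first components are the stabilization maps. Write $d=2n+1$ or $d=2n+2$, so that $n\geq12$ and $4n+5\leq5n-7$. The fiber sequences $\Theta_m\to B\STop(m)\to B\STop(m+1)$ give, in degrees $\leq4n+5$,
\begin{align*}
\pi_*\Theta_{2n}&=\QQ[2n]\oplus\QQ[4n-1]\oplus\textstyle\bigoplus_{i\geq1}\QQ[2n+4i+1],\\
\pi_*\Theta_{2n+1}&=\QQ[2n+1]\oplus\QQ[4n]\oplus\textstyle\bigoplus_{i\geq1}\QQ[2n+4i+2].
\end{align*}

Let $d=2n+2$. For $j\leq d-3$ we have $\pi_j\bF_d=\pi_{j+2n+1}\Theta_{2n+1}$, by Proposition \ref{source} and the Freudenthal theorem. This group has the same dimension as $\pi_j\bA(*)$ for $j\leq d-4$, and one dimension more for $j=d-3$. By Theorem \ref{main}(c), $\tau_d$ is bijective on $\pi_j$ for $j\leq d-5$. For $j=d-4$ both groups vanish. The statement for general $\xi$ follows as in Theorem \ref{main}(a).

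Let $d=2n+1$. The lower bound is Theorem \ref{main}(a). In degrees $\leq4n+5$, the minimal model of $\Theta_{2n}$ has generators $e$, $y$ and $x_i$, of degrees $2n$, $4n-1$ and $2n+4i+1$. It is zero in degree $4n+4$ and has no decomposable elements in degree $4n+6$. So $H^{4n+5}(\Theta_{2n})$ has a basis consisting of $ex_1$ and the generator $x_i$ with $4i+1=d+4$, if there is one. Since $\pi_{d+4}\bF_d=H_{4n+5}(\Theta_{2n})$, its dimension exceeds that of $\pi_{d+4}\bA(*)$ by one.
\end{proof}

For even $d$, an integral gap remains between Theorem \ref{main} and Proposition \ref{sharp}. The proof of Theorem \ref{main} locates it precisely: $\tau_d$ is $(d-5)$-connected if and only if $\pi_i\,\cC(D^{d-1})$ is abstractly isomorphic to $\pi_{i+2}\Wh$ for all $i\leq d-8$. Our method does not reach this case, because Theorem \ref{BP} concerns handlebodies of odd dimension. We expect that the parity is immaterial.

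\begin{conjecture}
The covariant part of $\tau^\%$ is $(d-4)$-connected also for even $d\geq10$.
\end{conjecture}

\end{document}
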